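\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}

\title{On Weyl's Law for $p$-adic Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\inv}{\mathrm{inv}}
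\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\begin{abstract}
We prove Weyl's law, with a power-saving remainder, for the discrete spectrum and the cuspidal spectrum of every semisimple symmetric space over a $p$-adic field. The main term is the elliptic part of the $\theta$-split side of the local relative trace formula.
\end{abstract}

\maketitle

\section{Introduction}

One of the first purposes of a trace formula is to count a discrete spectrum. Selberg used his formula to prove Weyl's law for cusp forms on congruence quotients of the upper half plane, and Lindenstrauss and Venkatesh \cite{LV07} extended this law to split adjoint groups. Arthur \cite{Art91} found a local trace formula for a $p$-adic group, and Waldspurger \cite{Wal95} found one for its Lie algebra. In \cite{Spa}, Sparling began to carry these formulas over to a $p$-adic symmetric space $X=H\backslash G$. He expanded one side of the resulting identity, the $\theta$-split side, in weighted orbital integrals.

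The spectrum that such a formula should count is the discrete part of $L^2(X)$. For real symmetric spaces it was determined by Flensted-Jensen \cite{FJ80} and by Oshima and Matsuki \cite{OM84}. For $p$-adic ones, Sakellaridis and Venkatesh \cite{SV17} and Delorme \cite{Del18} reduce the Plancherel decomposition to discrete spectra, which remain its unknown ingredient. They show that $L^2_{\disc}(X)^K$ is finite-dimensional for each compact open subgroup $K$, but give no estimate of its dimension. The distinguished tame supercuspidal representations are described in \cite{HM08}. In general, however, even a representation consisting of compactly supported functions on $X$ need not be supercuspidal \cite{KT08}.

In this paper we determine the size of the discrete spectrum. For congruence subgroups $K_n$ we prove that
\[
\dim L^2_{\disc}(X)^{K_n}=c\,q^{n\dim X}+O\bigl(q^{n(\dim X-\delta)}\bigr),
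\]
where $\delta>0$ and $c$ is the sum of the elliptic terms of the $\theta$-split side. We know of no earlier asymptotic formula for a general $X$. The closest work is that of Lapid and Shusterman \cite{LS26}, who relate the supercuspidal and discrete densities of a reductive group to the density of elliptic elements in a lattice. Over $\mathbb R$, the relation between discrete series and elliptic conormal vectors appears in \cite{HaW17}.

We now fix notation. Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. Let $\mathbb G$ be a connected reductive $F$-group, $\theta\ne1$ an $F$-involution, and $\mathbb H$ an open $F$-subgroup of $\mathbb G^\theta$. Write $G$ and $H$ for the groups of $F$-points and put $X=H\backslash G$. We assume that $G$ has compact center, as it does when $\mathbb G$ is semisimple. There is no splitness or tameness hypothesis, and $p=2$ is allowed.

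Let $\fg=\fh\oplus\fq$ be the decomposition into $\theta$-eigenspaces, and put $d=\dim\fq=\dim X$. Fix a nondegenerate symmetric form $B$ on $\fg$ that is invariant under $G$ and $\theta$, and a character $\psi$ of $F$ of conductor $\cO$. We use the self-dual measures on $\fg$, $\fh$ and $\fq$, the corresponding Haar measures on $G$ and $H$, and the quotient measure on $X$.

Let $R$ be the representation of $G$ on $L^2(X)$. A \emph{discrete series} of $X$ is an irreducible closed subrepresentation of $R$, which we identify with its space of smooth vectors. It is \emph{cuspidal} if these vectors have compact support. The closed spans of the two kinds of representation are $L^2_{\disc}(X)\supset L^2_{\cusp}(X)$, with orthogonal projections $P_{\disc}$ and $P_{\cusp}$.

A $\theta$-regular semisimple element of $\fq$ lies in the Lie algebra $\ft$ of a unique maximal $\theta$-split torus $T$. We call it \emph{elliptic} if $T$ is anisotropic, and we write $\fq_{\el}$ for the open cone of such elements. For $\varphi\in C_c^\infty(\fg)$ and a bounded measurable function $u$ on $X$, set
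\begin{equation}\label{Jell}
J_{\el}(\varphi,u):=\int_{H\backslash G}u(g)\int_{\fq_{\el}}\varphi(g^{-1}\xi g)\,d\xi\,dg.
\end{equation}
With $\fq$ in place of $\fq_{\el}$ and a compactly supported $u$, this is the $\theta$-split side of \cite{Spa}. The elliptic part needs no truncation. The Weyl integration formula for $\fq$ (\cite{RR96}, \cite[\S\S2.3--2.4]{Spa}) gives
\[
J_{\el}(\varphi,1)=\sum_{T}\frac{\vol(Z_H(T)\backslash Z_G(T))}{|W_H(T)|}
\int_{\ft}|D(Z)|^{\frac12}\int_{Z_G(T)\backslash G}\varphi(g^{-1}Zg)\,dg\,dZ,
\]
where $T$ runs over the $H$-conjugacy classes of anisotropic maximal $\theta$-split tori and $D$ is the discriminant.

\subsection{Outline}

In section \ref{s2} we construct an invariant polynomial $\Delta$ and estimate the volume of the part of $T^*X$ on which it is small. Away from this part, the discrete spectrum will be computed exactly. The difficulty is that $X$ is not compact, so a small set of directions might still carry a great deal of discrete spectrum. The next two sections rule this out.

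In section \ref{s3} we show that the discrete series in a Bernstein component have a bounded number of exponents, all of bounded conductor. This is a $p$-adic counterpart of a theorem of Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS20}. As in their work, the idea is to exclude a direction in which the inducing parameter is generic.

In section \ref{s4} we deduce that an element of $L^2_{\disc}(X)^{K_n}$ is determined by its values on a ball of radius $O(n)$. This is an effective form of the finiteness theorem of \cite{SV17,Del18}. It needs Bernstein's stabilization theorem with a bound that is linear in the level. Such bounds were recently obtained by Glazer, Lapid, Mao and Shusterman \cite{GLMS26}, and we claim no novelty for that step. We include a short derivation, from \cite{FL}, of the form that we use.

In section \ref{s5} we prove the main theorem. For $\varphi\in C_c^\infty(\fg)$ and large $n$, let $f_n\in C_c^\infty(G)$ be the function supported near $1$ with
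\[
f_n(\exp Y)=\int_{\fg}\varphi(\varpi^n\xi)\,\psi(-B(\xi,Y))\,d\xi .
\]

\begin{thm}\label{main}
There is a $\delta>0$, depending only on $X$, with the following property. For every $\varphi\in C_c^\infty(\fg)$ and every bounded measurable $u$, the integral \eqref{Jell} converges absolutely, and
\[
\tr\bigl(u\,R(f_n)P_\bullet\bigr)=q^{nd}J_{\el}(\varphi,u)+O_\varphi\bigl(\|u\|_\infty\,q^{n(d-\delta)}\bigr)
\]
both for $\bullet=\disc$ and for $\bullet=\cusp$.
\end{thm}

Here $u$ acts by multiplication. The theorem says that the discrete spectrum equidistributes over the elliptic part of $T^*X$, and that no mass escapes to infinity.

For an $\cO$-lattice $L\subset\fg$, put $L^*=\{\xi:B(\xi,L)\subset\cO\}$ and $K_n=\exp(\varpi^nL)$. If $\varphi=1_{L^*}$, then $R(f_n)$ is the projection onto the $K_n$-fixed vectors. Taking $u=1$ gives the following.

\begin{coro}[Weyl's law]\label{weyl}
For every lattice $L$, and for $\bullet=\disc$ or $\cusp$,
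\[
\dim L^2_\bullet(X)^{K_n}=c(L)\,q^{nd}+O\bigl(q^{n(d-\delta)}\bigr),\qquad c(L)=J_{\el}(1_{L^*},1).
\]
The constant $c(L)$ is positive if and only if some maximal $\theta$-split torus is anisotropic. In every case the noncuspidal discrete series contribute $O(q^{n(d-\delta)})$.
\end{coro}

The condition on tori is the $p$-adic form of the rank condition of \cite{FJ80,OM84}. When $X$ is a semisimple group, it always holds. The corollary then gives the asymptotics of $\sum_\pi(\dim\pi^{K_n})^2$, over the square-integrable or over the supercuspidal representations of that group.

\section{Preliminary Structure Theory}\label{s2}

\subsection{Lattices and Norms}

Fix a lattice $L\subset\fg$, and write $L_n=\varpi^nL$ and $K_n=\exp L_n$. Levels such as $n$ are always assumed to be large. Constants denoted $c$ or $C$, and implied constants, may depend on $X$ and on fixed auxiliary choices. They never depend on a level or on a representation.

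By the Campbell--Hausdorff formula, $K_n$ is a compact open subgroup. Moreover, for $Y\in L_a$ and $Y'\in L_b$ with $b\geq a$,
\begin{equation}\label{bch}
\begin{aligned}
\log(\exp Y\exp Y')&\in Y+Y'+L_{a+b-c},\\
\log[\exp Y,\exp Y']&\in[Y,Y']+L_{2a+b-c}.
\end{aligned}
\end{equation}
The filtrations defined by two lattices contain each other after a bounded shift of the index.

Embed $\mathbb G$ in a general linear group, and let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$. Put $G_\ell=\{g:\|g\|\le q^\ell\}$, and let $X_\ell$ be its image in $X$. This set is compact, open and $K_n$-stable, and $X_\ell G_{\ell'}\subset X_{\ell+\ell'}$. For $g\in G$ define a lattice in $\fq$ by
\[
\Lambda_g:=\fq\cap gL^*g^{-1}.
\]

\begin{lemma}\label{orbit}
For all large $m$ and all $x=Hg$, the stabilizer of $x$ in $K_m$ is $\exp(g^{-1}\fh g\cap L_m)$, and
\[
\vol(xK_m)\vol(\Lambda_g)=q^{-md}.
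\]
\end{lemma}

\begin{proof}
Let $Y\in L_m$. The equations of $g^{-1}\mathbb Hg$, evaluated at $\exp sY$, are convergent power series in $s\in\cO$. They vanish identically as soon as they have infinitely many zeros. Hence $\exp Y\in g^{-1}Hg$ if and only if $Y\in g^{-1}\fh g$.

The exponential map of $H$ has Jacobian of absolute value one on $\fh\cap gL_mg^{-1}$, because the eigenvalues of $\ad Y$ are small there. So $\vol(xK_m)=\vol(L_m)/\vol(\fh\cap gL_mg^{-1})$. This is the volume of the projection of $gL_mg^{-1}$ to $\fq$, whose dual lattice is $\varpi^{-m}\Lambda_g$.
\end{proof}

\subsection{An Invariant Polynomial}

We recall some facts from \cite{Vus74} and \cite{RR96}; see also \cite[\S2]{Spa}. The maximal $\theta$-split tori are conjugate under $\mathbb H(\bar F)$. Those defined over $F$ form finitely many $H$-conjugacy classes, and we fix a set $\mathcal T$ of representatives. For $T\in\mathcal T$, the algebraic quotient of $Z_G(T)$ by $Z_H(T)$ is a torus isogenous to $T$. Hence $Z_H(T)\backslash Z_G(T)$ is compact if $T$ is anisotropic.

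For $\xi\in\fg$, let $D(\xi)$ be the coefficient of $t^{\dim Z_G(T)}$ in $\det(t+\ad\xi)$. An element of $\fq$ is $\theta$-regular semisimple exactly when $D$ does not vanish on it. It is then $H$-conjugate to an element $Z$ of some $\ft$ with $T\in\mathcal T$, and we have $Z_G(Z)=Z_G(T)$ and $D(Z)=\det(\ad Z;\fg/\fg_Z)$.

For each $T\in\mathcal T$ that is not anisotropic, fix a nontrivial $F$-cocharacter $\nu_T$, with differential $Y_T\in\ft$. Since $B$ is nondegenerate on $\ft$, the linear form $B(\cdot,Y_T)$ is nonzero there.

\begin{lemma}\label{delta}
There is a $G$-invariant polynomial $\Delta$ on $\fg$, divisible by $D$ and nonzero on every Cartan subspace of $\fq$, such that:
\begin{itemize}
\item[(a)] if $T\in\mathcal T$ is not anisotropic, then $B(\cdot,Y_T)$ divides $\Delta|_{\ft}$;
\item[(b)] no $\xi\in\fq_{\el}$ with $\Delta(\xi)\ne0$ is $G$-conjugate to an element of $\fq\setminus\fq_{\el}$.
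\end{itemize}
\end{lemma}

\begin{proof}
The adjoint quotient map of $\fg$ is finite on $\ft$. It therefore sends a proper closed subset of $\ft_{\bar F}$, together with its Galois conjugates, to a set of dimension less than $\dim\ft$. So some invariant polynomial over $F$ vanishes on that subset but not on all of $\ft$.

For each $T\in\mathcal T$ choose a Cartan subalgebra of $\fg$ containing $\ft$, with absolute Weyl group $W$. Apply the previous paragraph to the subspaces $\ft\cap w\ft$ with $w\in W$ and $w\ft\ne\ft$, and also to the kernel of $B(\cdot,Y_T)$ when $T$ is not anisotropic. Let $\Delta$ be the product of $D$ and all the resulting polynomials. It is nonzero on every Cartan subspace because these are conjugate over $\bar F$, and (a) holds.

For (b), let $T,T_1\in\mathcal T$, and suppose that $Z\in\ft$, $\Delta(Z)\neq0$ and $gZg^{-1}\in\ft_1$. Choose $h\in\mathbb H(\bar F)$ with $h\ft_1h^{-1}=\ft$. Then $\Ad(hg)Z=wZ$ for some $w\in W$. Since $Z\in\ft\cap w^{-1}\ft$, we have $w\ft=\ft$. The centralizer of $Z$ centralizes $\ft$, so $hg$ normalizes $\ft$. Thus $gTg^{-1}=T_1$, and the two tori are isomorphic over $F$.
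\end{proof}

For $j\geq1$, let $E_j$ be the set of $\xi\in L^*$ with $|\Delta(\xi)|\geq q^{-j}$ that are $G$-conjugate into $\fq_{\el}$. Define $E'_j$ in the same way using $\fq\setminus\fq_{\el}$.

\begin{lemma}\label{linear}
There is an integer $C$ such that, for all $j\geq1$:
\begin{itemize}
\item[(a)] every element of $E_j'$ has the form $g^{-1}Zg$ with $g\in G_{Cj}$ and $Z\in\ft$, for some $T\in\mathcal T$ that is not anisotropic;
\item[(b)] $E_j+\varpi^{Cj}L^*$ is disjoint from $E_j'$;
\item[(c)] if $\xi\in\fq_{\el}$ and $g^{-1}\xi g\in E_j$, then $Hg\in X_{Cj}$.
\end{itemize}
The elements $Z$ in {\rm(a)} lie in a bounded set that is independent of $j$.
\end{lemma}

\begin{proof}
The last assertion follows from the finiteness of the adjoint quotient map on $\ft$. Now fix $j$. By Harish-Chandra's compactness lemma (\cite{HC70}; see \cite[\S4.2]{Spa}), the pairs
\[
(Z,g)\in\ft\times Z_G(T)\backslash G,\qquad g^{-1}Zg\in L^*,\qquad|\Delta(Z)|\geq q^{-j},
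\]
form a compact set. So $E_j$ and $E'_j$ are compact, and they are disjoint by Lemma \ref{delta}. It follows that (a), (b) and (c) hold with some integer $k$ in place of $Cj$. For (c) we use the compactness of $Z_H(T)\backslash Z_G(T)$.

That they hold for a pair $(j,k)$ is a first-order statement about the valued field $F$, with parameters in $F$. A subset of $\mathbb Z^2$ defined by such a statement is a Presburger set, and a function with a Presburger graph is piecewise linear \cite{Den84,Clu03}. The least admissible $k\geq0$ is therefore $O(j)$.
\end{proof}

\subsection{Two Volume Estimates}

The polar decomposition of Benoist and Oh \cite[Theorem 1.1]{BO07} provides finitely many $(\theta,F)$-split tori $A_i$, of a common dimension $r$, and a compact set $\mathcal C\subset G$ such that
\begin{equation}\label{polar}
G=\bigcup_i\ \bigcup_{\beta\in X_*(A_i)}H\,\beta(\varpi)\,\mathcal C .
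\end{equation}
We have absorbed the compact groups $A_i(\cO)$ into $\mathcal C$.

\begin{lemma}\label{volume}
There is a $\delta_0>0$ such that, for all $\ell,j\geq1$,
\begin{align}
\int_{X_\ell}\vol\{\xi\in\Lambda_g:|\Delta(\xi)|\le q^{-j}\}\,dg&=O(\ell^{\,r}q^{-\delta_0j}),\label{vol1}\\
\int_{X}\vol\{\xi\in\Lambda_g\cap\fq_{\el}:|\Delta(\xi)|\le q^{-j}\}\,dg&=O(j^rq^{-\delta_0j}).\label{vol2}
\end{align}
Moreover, $J_{\el}(1_{L^*},1)$ is finite.
\end{lemma}

\begin{proof}
Write $g=ha\omega$ as in \eqref{polar}, with $a=\beta(\varpi)$. Then $\theta(g)^{-1}g=\theta(\omega)^{-1}a^2\omega$, so $\beta=O(\ell)$ if $g\in G_\ell$. For a fixed large $m$, the set $X_\ell$ therefore consists of $O(\ell^{\,r})$ orbits of $K_m$. Lemma \ref{orbit} gives $\int_{X_\ell}\vol(\Lambda_g)\,dg=O(\ell^{\,r})$.

Over $\bar F$, each $A_i$ lies in a maximal $\theta$-split torus. Hence there is a $Z_i\in\fq$, fixed by $A_i$, with $\Delta(Z_i)\ne0$. We can take it so small that $\omega^{-1}Z_i\omega\in L^*$ for all $\omega\in\mathcal C$. Then $hZ_ih^{-1}\in\Lambda_g$, so the maximum of $|\Delta|$ on $\Lambda_g$ is bounded below independently of $g$. By \cite[Lemma 2.4]{KlT07}, every nonzero polynomial $P$ of degree at most $k$ satisfies
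\[
\vol\bigl\{y\in\cO^d:|P(y)|\le\epsilon\max\nolimits_{\cO^d}|P|\bigr\}\le C_{F,d,k}\,\epsilon^{1/dk}.
\]
Applying this in a basis of $\Lambda_g$ proves \eqref{vol1}.

By Lemma \ref{linear}(c), elliptic elements of $\Lambda_g$ with $|\Delta|\geq q^{-i}$ occur only over $X_{Ci}$. Summing \eqref{vol1} over the shells $|\Delta|=q^{-i}$ with $i\geq j$ proves \eqref{vol2}. The last assertion follows, since the remaining elements occur only over $X_C$.
\end{proof}

\section{The Exponents of the Discrete Series}\label{s3}

Let $M$ be a Levi subgroup of $G$ with split center $A_M$, and let $\mathcal P(M)$ be the set of parabolic subgroups with Levi component $M$. Let $\mathfrak o$ be an orbit of irreducible supercuspidal representations of $M$ under unramified twists. For $\sigma\in\mathfrak o$, write $\omega_\sigma$ for its central character on $A_M$, and $I_P\sigma$ for the normalized induced representation.

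Since $G$ has compact center, the Killing form gives a rational inner product on $\fa_M=X_*(A_M)\otimes\mathbb R$. It is invariant under every automorphism of $\mathbb G$ that preserves $M$. For $g\in G$, put $\theta_g=\Ad(g)\,\theta\Ad(g)^{-1}$ and $H_g=gHg^{-1}$.

\subsection{Special Cocharacters}

For $P=MN\in\mathcal P(M)$ the set $P\backslash G/H$ is finite \cite[Corollary 6.16]{HW93}, and it indexes an $H$-stable filtration of $I_P\sigma$. Call $PgH$ \emph{relevant} for $\sigma$ if the corresponding subquotient has a nonzero $H$-invariant linear form. By Frobenius reciprocity, this means that $\sigma$ has a nonzero linear form that transforms under $P\cap H_g$ by a fixed product of powers of modulus characters. The next lemma is standard; compare \cite{BD08}.

\begin{lemma}\label{mackey}
A relevant double coset has a representative $g$ with $\theta_g(M)=M$.
\end{lemma}

\begin{proof}
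The group $P$ contains a $\theta_g$-stable maximal split torus \cite[Lemma 2.4]{HW93}. After changing $g$ by an element of $P$, we may assume that this torus lies in $M$. Then $\fm\cap\theta_g\fn$ is the nilradical of a parabolic subalgebra of $\fm$. For $Y$ in it, $\exp(Y+\theta_gY)$ is a unipotent element of $P\cap H_g$ with image $\exp Y$ in $M$. Modulus characters are trivial on unipotent elements, so the linear form is invariant under all $\exp Y$. Since $\sigma$ is supercuspidal, $\fm\cap\theta_g\fn=0$. The roots of $M$ are stable under negation, so $\fm\subset\theta_g\fm$, and equality holds by dimension.
\end{proof}

\begin{definition}
We fix a finite list of cocharacters of $A_M$, independent of $\mathfrak o$, and say when an entry is \emph{special} for $\sigma\in\mathfrak o$.
\begin{itemize}
\item[(i)] For each root $\alpha$ of $A_M$, choose a nonzero cocharacter $\beta_\alpha$ orthogonal to $\ker\alpha$. Let $M_\alpha\supset M$ be the Levi subgroup with $\fa_{M_\alpha}=\ker\alpha$. The entry $\beta_\alpha$ is special if the representation of $M_\alpha$ parabolically induced from $\sigma$ is reducible.
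\item[(ii)] For each $P\in\mathcal P(M)$ and each double coset $PgH$ that has a representative with $\theta_g(M)=M$, fix one such $g$ and a basis of $X_*(A_M)^{\theta_g}$. The members of this basis are special if $PgH$ is relevant.
\end{itemize}
\end{definition}

\begin{lemma}\label{special}
If $\beta$ is special for $\sigma$, then $(\omega_\sigma\circ\beta)^2$ takes positive real values. Moreover, $\omega_\sigma\circ\beta$ lies in a set that depends only on $\mathfrak o$ and has $O(1)$ elements.
\end{lemma}

\begin{proof}
In case (ii), $\beta(F^\times)\subset P\cap H_g$. So $\omega_\sigma\circ\beta$ is a positive character determined by $P$, $g$ and $\beta$.

In case (i), let $\eta$ be the modulus character of a parabolic subgroup of $M_\alpha$ with Levi component $M$. Twisting by an unramified character of $M_\alpha$ changes neither the reducibility nor $\omega_\sigma\circ\beta_\alpha$. So we may write $\sigma=\sigma_0\otimes\eta^s$ with $\sigma_0$ unitary and $s$ real. By theorems of Harish-Chandra and Silberger (\cite[\S5.4]{Sil79}, \cite{Sil80}), reducibility implies that $\sigma_0$ is fixed by a nontrivial element of $N_{M_\alpha}(M)/M$, and for each $\sigma_0$ it occurs for at most two real $s$.

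That element sends $\beta_\alpha$ to $-\beta_\alpha$, so $(\omega_{\sigma_0}\circ\beta_\alpha)^2=1$. Two such $\sigma_0$ differ by an unramified character $\chi$ with $\chi(\beta_\alpha(\varpi))=\pm1$. Modulo the unramified characters of $M_\alpha$, there are finitely many such $\chi$.
\end{proof}

\subsection{A Constraint on the Cuspidal Support}

\begin{prop}\label{span}
Suppose that a discrete series $\pi$ of $X$ is a quotient of $I_P\sigma$, with $P\in\mathcal P(M)$. Then the cocharacters that are special for $\sigma$ span $\fa_M$.
\end{prop}

\begin{proof}
Suppose instead that a nonzero $\nu\in X_*(A_M)$ is orthogonal to all of them. Put $z=\nu(\varpi)$. Changing the sign of $\nu$ if necessary, we may assume that $|\omega_\sigma(z)|\geq1$. Let $Q=Z_G(\nu)U$ be the parabolic subgroup such that conjugation by $z$ contracts the opposite radical $\bar U$. Then $\delta_Q(z)>1$.

First we arrange that $P\subset Q$. Move a generic point of the chamber of $P$ along a line parallel to $\nu$ until it reaches the chamber of a parabolic subgroup of $Q$. Each wall $\ker\alpha$ that we cross has $\alpha(\nu)\neq0$, so $\beta_\alpha$ is not special. The two representations of $M_\alpha$ induced from $\sigma$ are then irreducible. They have the same composition factors, so they are isomorphic. By induction in stages, the crossing does not change $I_P\sigma$. We may thus write $I_P\sigma=I_Q\tau$, where $z$ acts on $\tau$ by the scalar $\omega_\sigma(z)$.

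Let $\phi_f\in L^2(X)$ be the image of $f\in I_Q\tau$, and let $\lambda(f)=\phi_f(H)$. This is a nonzero $H$-invariant form. If $PgH$ is relevant, with $g$ its chosen representative, then $\nu$ is orthogonal to the fixed space of $\theta_g$ in $\fa_M$. So $\theta_g\nu=-\nu$. The parabolic $\theta_gQ$ is then opposite to $Q$, and $QgH$ is open. The complement of these open sets contains no relevant double coset. Therefore $\lambda$ is nonzero on the functions supported in one of them. Replacing $(\theta,H)$ by $(\theta_g,H_g)$, we may assume that this set is $QH$ and that $\theta\nu=-\nu$.

The group $Q\cap H=Z_G(\nu)\cap H$ is reductive, hence unimodular. By Frobenius reciprocity there is a nonzero linear form $\ell$ on $\tau$ such that
\[
\lambda(f)=\int_{(Q\cap H)\backslash H}\ell(f(h))\,dh
\]
whenever $f$ is supported in $QH$. Choose $w$ with $\ell(w)\ne0$. For a compact open subgroup $\Gamma\subset\bar U$, let $f_\Gamma\in I_Q\tau$ be supported on $Q\Gamma$ and equal to $w$ on $\Gamma$. Near the base point, $\bar U$ is a coordinate chart for $(Q\cap H)\backslash H$, and the invariant measure has constant density in it. A point $\bar u$ has a representative $y\bar u\in H$ with $y\in Q$ close to $1$. Hence $\lambda(f_\Gamma)=c\vol(\Gamma)$ for all small $\Gamma$, with $c\neq0$.

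Fix such a $\Gamma$ and put $\phi=\phi_{f_\Gamma}$. Since $zf_\Gamma=\delta_Q(z)^{1/2}\omega_\sigma(z)f_{z\Gamma z^{-1}}$, we obtain
\[
|\phi(Hz^k)|=c'\,|\omega_\sigma(z)|^k\,\delta_Q(z)^{-k/2}\qquad(k\gg0),
\]
with $c'>0$. An element of $\fq$ is determined by its components in the Lie algebras of $Z_G(\nu)$ and $\bar U$. It follows that $\vol(\Lambda_{z^k})=O(\delta_Q(z)^{-k})$. Choose $m$ so that $K_m$ fixes $\phi$. By Lemma \ref{orbit}, the volume of the orbit $Hz^kK_m$ is at least a positive multiple of $\delta_Q(z)^k$. So infinitely many of these orbits are distinct, and the integrals of $|\phi|^2$ over them are bounded below. This contradicts $\phi\in L^2(X)$.
\end{proof}

\begin{thm}\label{exponents}
Let $P'=M'N'$ be a parabolic subgroup of $G$.
\begin{itemize}
\item[(a)] There is an open subgroup of $A_{M'}$ that acts trivially on the Jacquet module $\pi_{N'}$ of every discrete series $\pi$ of $X$.
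\item[(b)] For each Bernstein component $\mathfrak s$ and each $z\in A_{M'}$, there is a monic polynomial of degree $O(1)$ that annihilates $z$ on $\pi_{N'}$ for every discrete series $\pi$ of $X$ in $\mathfrak s$.
\end{itemize}
\end{thm}

\begin{proof}
Represent $\mathfrak s$ by $(M,\mathfrak o)$, with $M$ in a fixed finite set. Every irreducible $\pi$ in $\mathfrak s$ is a quotient of some $I_P\sigma$ with $\sigma\in\mathfrak o$. Choose $k\geq1$ so that $kX_*(A_M)$ lies in the lattice generated by any spanning subset of our finite list. If $\pi$ is a discrete series, Lemma \ref{special} and Proposition \ref{span} leave $O(1)$ possibilities for $\omega_\sigma^k$, and show that $\omega_\sigma^{2k}$ is positive. The $k$-th powers have finite index in $A_M$, so there are $O(1)$ possibilities for $\omega_\sigma$.

By the geometric lemma \cite{BZ77}, $(I_P\sigma)_{N'}$ has a filtration with $O(1)$ steps. On each step $A_{M'}$ acts by a character $\delta_{P'}^{1/2}\cdot(w\omega_\sigma)|_{A_{M'}}$, with $w$ in a fixed finite set. This gives (b). It also gives (a), for the compact open subgroup of $2k$-th powers in $A_{M'}(\cO)$.
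\end{proof}

\section{Analysis at Infinity}\label{s4}

In the first three subsections, $G$ may be any connected reductive $p$-adic group. Write $G^1$ for the common kernel of its unramified characters.

\subsection{Shift Operators}

Fix a maximal split torus $A_0$ with centralizer $M_0$, and a minimal parabolic subgroup containing $M_0$. Let $K$ be the maximal compact subgroup attached to a special point of the apartment of $A_0$. We take $L$ to be the Moy--Prasad lattice of depth zero at this point \cite{MP94}.

Let $\mu:M_0\to\fa_0=X_*(A_0)\otimes\mathbb R$ be the homomorphism with $\mu(\beta(\varpi))=\beta$, and let $M_0^+$ be the preimage of the dominant cone. The lattice $L$ is $K$-stable, and it is the sum of its intersections with $\fm_0$ and the root spaces. For $m\in M_0$, the map $\Ad(m)$ preserves $L\cap\fm_0$ and sends $L\cap\fg_\alpha$ into $L_{\lfloor\alpha(\mu(m))\rfloor}$. In particular, $K_n$ is normal in $K$ and has Iwahori factorizations.

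For a compact group $\Gamma$, write $e_\Gamma$ for averaging over $\Gamma$. Put $e=e_{K_n}$ and $S_m=e\,m\,e$. We use the following facts from \cite[\S4.1]{Cas}. First, $S_mS_{m'}=S_{mm'}$ for $m,m'\in M_0^+$. Second, let $P=MN$ be standard, let $z\in A_M$ strictly contract $N$, and let $V$ be admissible. Decompose
\[
V^{K_n}=V_P^{\inv}\oplus V_P^{\nil}
\]
into the parts on which $S_z$ is invertible and nilpotent. Then $V_P^{\nil}$ is the kernel of the projection $V^{K_n}\to(V_N)^{K_n\cap M}$. This projection intertwines $S_m$, for $m\in M_0^+$, with the corresponding operator for $M$. Both summands are stable under these $S_m$ and under $K\cap M$.

For a simple root $\alpha$, let $P=MN$ be the corresponding maximal parabolic subgroup, and write $V_\alpha^{\inv}$ and $V_\alpha^{\nil}$ for the two summands. Let $z_\alpha$ be the value at $\varpi$ of a positive integral multiple of the fundamental coweight. We attach two functions to $\alpha$.

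Let $\deg=\deg_\alpha$ be the linear form on $\fa_0$ that is $1$ on $\alpha^\vee$, and $0$ on the other simple coroots and on the central subspace. It defines a homomorphism on $M$, which is a positive multiple of $\log\delta_{\bar P}$. Extend it to $G$ by $\deg(\kappa m\bar u)=\deg m$ for $\kappa\in K$ and $\bar u\in\bar N$. For $y\in N$ we have \cite[\S II.3]{Wal03}
\begin{equation}\label{proper}
\deg y\geq0,\qquad\log\|y\|=O(1+\deg y).
\end{equation}

Next, let $\mu_M:M\to\fa_0$ be the Cartan projection of $M$, and put $\gap(m)=\alpha(\mu_M(m))$. If $\gap(m)\geq0$, then $m\in(K\cap M)M_0^+(K\cap M)$, and for $v\in V^{K_n}$,
\begin{equation}\label{fixed}
mv\text{ is fixed by }\exp\bigl(\bar\fn\cap L_{n-\lfloor\gap(m)\rfloor}\bigr).
\end{equation}
The triangle inequality for the Cartan projection gives
\begin{equation}\label{lip}
\gap(m'm)-\gap(m)=O(1+\log\|m'\|).
\end{equation}

\subsection{Stabilization}

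\begin{thm}[compare \cite{GLMS26}]\label{stab}
There is a constant $C$ such that $S_mV_\alpha^{\nil}=0$ whenever $V$ is admissible, $m\in M_0^+$ and $\alpha(\mu(m))\geq Cn$.
\end{thm}

We prove this by induction on $\dim G$. For a supercuspidal $V$, the theorem says that matrix coefficients of $K_n$-fixed vectors are supported in $G_{O(n)}$ modulo the center. This is property (PSC) of \cite{FL}. By induction, it holds for the connected semisimple normal subgroups of all proper Levi subgroups of $G$.

Under this hypothesis, \cite[Theorem 1]{FL} gives the following. Let $P=MN$ be a maximal parabolic subgroup, and let $\tau$ be an irreducible representation of $M$. Then the matrix coefficients on $K_n$-fixed vectors of the standard intertwining operator for $\tau$ are rational functions of $q^{-s}$ of degree $O(n)$, uniformly in $\tau$.

We turn this into a support theorem for the Radon transform. The link between that transform and stabilization is due to Bezrukavnikov and Kazhdan \cite{BK15}.

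\begin{lemma}\label{radon}
Under the induction hypothesis, there is a constant $C_0$ with the following property. Let $f\neq0$ be a compactly supported function on $K_n\backslash G/\bar N$, and let $\rho$ be the maximum of $\deg$ on its support. Then there are $\kappa\in K$ and $m\in M$ with
\[
\deg m\geq\rho-C_0n\qquad\text{and}\qquad\int_Nf(\kappa ym)\,dy\neq0 .
\]
\end{lemma}

\begin{proof}
Put $t=q^{-s}$ and $\tau_s=\tau\otimes t^{-\deg}$. For $w\in\tau$, define a $K_n$-fixed section of $I_{\bar P}\tau_s$ by
\[
f_s(g)=\int_Mf(g^{-1}m)\,\delta_{\bar P}(m)^{1/2}\,\tau_s(m)w\,dm .
\]
Its restriction to $K$ is a finite sum of rational powers of $t$ with vector coefficients. Write $\ord$ for the least exponent that occurs in such a sum or series. Irreducible representations separate the elements of $C_c^\infty(M)$, so we can choose $\tau$ and $w$ with $\ord f_s=-\rho$.

Let $J:I_{\bar P}\tau_s\to I_P\tau_s$ be the intertwining operator, and $\bar J$ the one in the opposite direction. Up to a fixed rescaling of $s$, on $K_n$-fixed vectors we have
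\[
J=A(t)/a(t),\qquad\bar J=\bar A(t^{-1})/\bar a(t^{-1}),
\]
with polynomial matrices $A,\bar A$ and scalar polynomials $a,\bar a$, all of degree $O(n)$. The product $\bar JJ$ is a nonzero scalar function \cite[\S IV.3]{Wal03}. So $\bar A(t^{-1})A(t)$ is a nonzero scalar Laurent polynomial of order at most $O(n)$. It follows that $\ord(Jf_s)\le-\rho+C_0n$.

For small $|t|$ the operator $J$ is given by integration over $N$. By \eqref{proper}, each power of $t$ receives contributions only from a compact subset of $N$. So, as an identity of series in $t$,
\[
(Jf_s)(\kappa)=\int_M\Bigl(\int_Nf(\kappa^{-1}ym)\,dy\Bigr)\delta_{\bar P}(m)^{1/2}\,t^{-\deg m}\,\tau(m)w\,dm .
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $V_0$ be the intersection of the spaces $V_\gamma^{\nil}$ over all simple roots $\gamma$, and put
\[
\mathcal S=\{\mu(m):m\in M_0^+,\ S_mV_0\ne0\}.
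\]
This set is finite modulo the central subspace, because each $S_{z_\gamma}$ is nilpotent on $V_0$.

Decompose $V_\alpha^{\nil}$ under the commuting operators $S_{z_\gamma}$. One summand is $V_0$, and each of the others lies in $V_\gamma^{\inv}$ for some $\gamma\neq\alpha$. Such a summand embeds in a Jacquet module, to which the induction hypothesis applies. Together with the Cartan decomposition of $M$, this gives a constant $C_1$ such that
\begin{equation}\label{reduce}
v\in V_\alpha^{\nil},\quad m\in M,\quad\gap(m)\geq C_1n,\quad e\,mv\neq0\quad\Longrightarrow\quad\mu_M(m)\in\mathcal S.
\end{equation}
By \eqref{fixed}, we can also require that $K\cap\bar N$ fix $mv$ whenever $\gap(m)\geq C_1n$.

We may assume that $\mathcal S$ is nonempty. Choose $x_0\in\fa_0$ on which every simple root equals $1$. Let $\ell$ be the maximum of $\deg_\gamma(x)/\deg_\gamma(x_0)$ over all $\gamma$ and all $x\in\mathcal S$. A dominant $x$ satisfies $\gamma(x)\le2\deg_\gamma(x)$. By \eqref{reduce}, it is therefore enough to prove that $\ell=O(n)$. We assume that $\ell/n$ exceeds a large constant and derive a contradiction.

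Let the maximum be attained at the root $\alpha$ and the point $\mu(m_0)$. Choose $v\in V_0$ with $S_{m_0}v\neq0$. From now on $P$, $\deg$ and $\gap$ refer to this $\alpha$, and $\rho=\deg m_0$. For $x\in\mathcal S$, the difference $\ell x_0-x$ is a nonnegative combination of simple coroots modulo the central subspace. The coefficient of $\alpha^\vee$ is $\rho-\deg x$. Hence
\begin{equation}\label{facet}
\deg x\le\rho\qquad\text{and}\qquad\alpha(x)\geq\ell-2(\rho-\deg x)\qquad(x\in\mathcal S).
\end{equation}

Define a function on $K_n\backslash G/\bar N$ with values in $V^{K_n}$ by
\[
f(\kappa m\bar u)=\begin{cases}e\,\kappa m\,v&\text{if }\gap(m)\geq C_1n\text{ and }m\in m_0G^1,\\0&\text{otherwise.}\end{cases}
\]
It is well defined by the choice of $C_1$. By \eqref{reduce} and \eqref{facet}, it has compact support, it is nonzero at $m_0$, and the maximum of $\deg$ on its support is $\rho$. Apply Lemma \ref{radon} to a coordinate of $f$ that is nonzero at $m_0$. We obtain $\kappa$ and $m$ with $\deg m\geq\rho-C_0n$ and $\int_Nf(\kappa ym)\,dy\neq0$.

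The integrand vanishes unless $\deg y\le C_0n$. Put $z=z_\alpha$. By \eqref{proper}, there is a $k=O(n)$ such that $k\deg z>C_0n$ and the integrand is supported in
\[
N'=z^{-k}(K_n\cap N)z^k .
\]
Write $y\in N'$ in its Iwasawa decomposition $\kappa_ym_y\bar u_y$. Then $m_y$ and $\bar u_y$ lie in $G_{O(n)}$, and $f(\kappa ym)=f(\kappa\kappa_ym_ym)$.

For one $y$ this value is nonzero. For that $y$, \eqref{reduce} and \eqref{facet} give $\gap(m_ym)\geq\ell-O(n)$. By \eqref{lip}, the same kind of bound holds for $\gap(m)$, and for $\gap(m_ym)$ with any $y\in N'$. Since $\ell/n$ is large, all these numbers exceed $C_1n$, and \eqref{fixed} shows that every $\bar u_y$ fixes $mv$. Also $m_y\in G^1$. Thus
\[
f(\kappa ym)=\kappa\,e\,ym\,v\qquad(y\in N').
\]
The integral is therefore a multiple of $\kappa\,e\,e_{N'}mv$. Now $z^kmv$ is fixed by $K_n\cap\bar N$, and $K_n\cap M$ normalizes $N'$. So the Iwahori factorization gives
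\[
e\,e_{N'}mv=e\,z^{-k}\,e\,z^kmv .
\]
Since $\deg(z^km)>\rho$, we have $e\,z^kmv=0$ by \eqref{reduce} and \eqref{facet}. The integral vanishes, which is a contradiction.
\end{proof}

\begin{coro}\label{nilp}
Let $z=\beta(\varpi)$ with $\beta$ dominant, and let $V$ be admissible. The nilpotent part of $S_z$ on $V^{K_n}$ has order of nilpotence $O(n)$.
\end{coro}

\begin{proof}
A power of $z$ is the product of a central element and of positive powers of the $z_\alpha$ with $\alpha(\beta)>0$. So the subspace on which $S_z$ is nilpotent is the sum of the corresponding spaces $V_\alpha^{\nil}$. Apply Theorem \ref{stab} to $m=z^k$.
\end{proof}

\subsection{Bernstein Projectors}

\begin{lemma}\label{projector}
For every idempotent $\varepsilon$ of the Bernstein center \cite{Ber84}, the function $h=\varepsilon*e$ is supported in $G_{O(n)}$, uniformly in $\varepsilon$.
\end{lemma}

\begin{proof}
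The function $h$ is bi-invariant under $K_n$ and invariant under conjugation by $K$. Bernstein components are stable under unramified twists, so $h$ is supported in $G^1$. By the Cartan decomposition, it suffices to show that $h$ vanishes on $Km^{-1}$ when $m\in M_0^+$ and $\alpha(\mu(m))\geq C'n$, for some simple root $\alpha$ and a suitable $C'$.

Let $P=MN$ correspond to $\alpha$. The Jacquet functor intertwines $\varepsilon$ with an idempotent $\varepsilon_M$ of the Bernstein center of $M$. By induction on the dimension, $h_M=\varepsilon_M*e_{K_n\cap M}$ is supported in $G_{O(n)}$. By \eqref{lip}, we can choose $C'$ so that $m$, and every $m'm$ with $h_M(m')\ne0$, has gap greater than the bound $Cn$ of Theorem \ref{stab}.

Let $V$ be admissible and $v\in V^{K_n}$. By that theorem and the Cartan decomposition of $M$, both of the vectors
\[
h\,mv=\varepsilon\,e\,mv\qquad\text{and}\qquad\int_Mh_M(m')\,e\,m'mv\,dm'
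\]
lie in $V_\alpha^{\inv}$. They have the same image in $V_N$, so they are equal. Irreducible representations separate the Hecke algebra, and therefore
\[
h\,m\,e=\int_Mh_M(m')\,e\,m'm\,e\,dm'
\]
as functions on $G$. The right side vanishes on $K$. The value of the left side at $\kappa\in K$ is $h(\kappa m^{-1})$.
\end{proof}

\subsection{Restriction to a Ball}

We return to the symmetric space. The next statement does not depend on the lattice that defines $K_n$.

\begin{thm}\label{ball}
There is a constant $C$ such that restriction to $X_{Cn}$ is injective on $L^2_{\disc}(X)^{K_n}$.
\end{thm}

\begin{proof}
First let $V$ be a finite sum of discrete series that lie in one Bernstein component, and let $\phi\in V^{K_n}$. Write $\lambda$ for evaluation at the base point of $X$.

The roots of the tori $A_i$ in \eqref{polar} cut their cocharacter lattices into finitely many closed chambers, each a finitely generated monoid. Fix one chamber. Let $A^+$ be its image under $\beta\mapsto\beta(\varpi)$, with generators $z_1,\dots,z_k$. Choose $A_0\supset A_i$ and positive roots for which $A^+$ is dominant, and let $K'_n$ be the corresponding congruence subgroups. The chamber determines a standard parabolic subgroup $P$ with Levi component $Z_G(A_i)$, and $\theta P=\bar P$. So $\fh+\operatorname{Lie}\bar P=\fg$. By the inverse function theorem, there is a $c$ with
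\[
K'_{m+c}\subset H\,(\bar P\cap K'_m)\qquad\text{for all large }m.
\]

Choose $m=n+O(1)$ so that $K'_m$ fixes $v=R(\omega)\phi$ for every $\omega\in\mathcal C$. For $a\in A^+$, the vector $av$ is fixed by $\bar P\cap K'_m$. Form the operators $S_a$ with the group $K'_{m+c}$. Then
\begin{equation}\label{value}
\phi(Ha\omega)=\lambda(av)=\lambda(S_av).
\end{equation}
The invertible part of $S_{z_i}$ embeds in the action of $z_i$ on a Jacquet module of $V$. By Theorem \ref{exponents}(b) and Corollary \ref{nilp}, each $S_{z_i}$ therefore satisfies a monic equation of degree $O(n)$. Hence every $S_a$ is a linear combination of operators $S_{a'}$ with $a'\in A^+\cap G_{O(n)}$. By \eqref{value} and \eqref{polar}, there is a constant $C_2$, independent of the component, such that $\phi=0$ if $\phi$ vanishes on $X_{C_2n}$.

Now let $\phi$ be a $K_n$-fixed vector in an arbitrary finite sum of discrete series. By Lemma \ref{projector}, its projection to each Bernstein component is $R(h)\phi$ for some $h$ supported in $G_{C_3n}$. If $\phi$ vanishes on $X_{(C_2+C_3)n}$, then each projection vanishes on $X_{C_2n}$, and so $\phi=0$. These vectors $\phi$ therefore form a finite-dimensional space. That space is dense in $L^2_{\disc}(X)^{K_n}$, so the two coincide.
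\end{proof}

\section{Weyl's Law}\label{s5}

\subsection{Non-elliptic Characters}

For a real number $x$, abbreviate $L_{\lceil xn\rceil}$ to $L[x]$, and put $K[x]=\exp L[x]$. For a subspace $\mathfrak v\subset\fg$, put $\mathfrak v[x]=\mathfrak v\cap L[x]$. The next proof adapts the argument that a split type survives in a Jacquet module; compare \cite{BuK93}. The numerical margins absorb all constants, which is why $p$ plays no role.

\begin{lemma}\label{split}
Let $T\in\mathcal T$ be not anisotropic. Let $Z$ lie in a fixed bounded subset of $\ft$, and suppose that $|\Delta(Z)|\geq q^{-n/100}$. Put
\[
\chi(\exp Y)=\psi(\varpi^{-n}B(Z,Y)).
\]
For large $n$, no discrete series of $X$ contains a nonzero vector on which $K[0.54]$ acts by $\chi$.
\end{lemma}

\begin{proof}
Suppose that $v\in\pi$ is such a vector. Put $z=\nu_T(\varpi)$. Let $P=MN$ be the parabolic subgroup with $M=Z_G(\nu_T)$ whose radical is contracted by $z$. At the cost of replacing $0.54$ by $0.55$, we may assume that $L$ is the sum of its intersections with the weight spaces of $\nu_T$.

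Let $W\subset\pi$ be the $\chi$-eigenspace of $K[0.7]$. By \eqref{bch}, the group $K[0.4]$ preserves $W$. For $Y,Y'\in L[0.4]$, the commutator of $\exp Y$ and $\exp Y'$ acts on $W$ by the scalar
\[
b(Y,Y')=\psi\bigl(\varpi^{-n}B([Z,Y],Y')\bigr).
\]
Since $Z$ is orthogonal to $\fn$ and $\bar\fn$, the exponential map defines actions of the additive groups $\fn[0.4]$ and $\bar\fn[0.4]$ on $W$. These actions commute with $\exp\fm[0.4]$.

The centralizer of $Z$ lies in $M$, and $D$ divides $\Delta$. So $\ad Z$ is invertible on $\fn\oplus\bar\fn$, with inverse of norm $O(q^{n/100})$. Hence $b$ is a perfect pairing of $\fn$ with $\bar\fn$. The annihilator of $\fn[x]$ lies between $\bar\fn[1.02-x]$ and $\bar\fn[0.98-x]$, and the same holds with $\fn$ and $\bar\fn$ exchanged. Let $\Gamma=\fn[0.5]$, and let $\bar\Gamma\subset\bar\fn$ be its annihilator. Their actions on $W$ commute. Let $W_0$ be the space of vectors in $W$ fixed by both.

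Take a nonzero component of $v$ in the decomposition of $W$ under $\Gamma\times\bar\Gamma$. Its eigencharacter is trivial on $\fn[0.55]\times\bar\fn[0.55]$. It is therefore given by pairing with elements of $\bar\fn[0.43]$ and $\fn[0.43]$. Translating by these elements, with suitable signs, produces a nonzero $w\in W_0$ on which $\exp\fm[0.55]$ still acts by $\chi$.

Write $e_\Gamma$ for averaging over $\exp\Gamma$. We claim that $e_\Gamma z$ maps $W_0$ injectively into itself. Let $w_1\in W_0$. The vector $zw_1$ is fixed by $\Gamma'=\Ad(z)\Gamma\subset\Gamma$, and by its annihilator $\bar\Gamma'=\Ad(z)\bar\Gamma\supset\bar\Gamma$. It lies in $W$, by the Iwahori factorization of $K[0.7]$. So $e_\Gamma zw_1\in W_0$. For $Y\in\Gamma$, the vector $\exp(Y)zw_1$ is an eigenvector of $\bar\Gamma'$, and its eigencharacter is trivial exactly when $Y\in\Gamma'$. Hence
\[
e_{\bar\Gamma'}\,e_\Gamma\,zw_1=[\Gamma:\Gamma']^{-1}zw_1,
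\]
which proves the claim.

It follows that $e_\Gamma z^kw=(e_\Gamma z)^kw\neq0$ for every $k\geq1$. Thus the average of $w$ over $z^{-k}\exp(\Gamma)z^k$ never vanishes. These groups exhaust $N$, so $w$ has nonzero image in $\pi_N$. By Theorem \ref{exponents}(a), for large $n$ the character $\chi$ is then trivial on $\exp(FY_T\cap L[0.55])$. So $|B(Z,Y_T)|=O(q^{-0.45n})$. By Lemma \ref{delta}(a), this contradicts the lower bound for $|\Delta(Z)|$.
\end{proof}

\subsection{The Trace Formula on a Cell}

Put $m=\lceil0.51n\rceil$. A \emph{cell} is a coset $\Omega$ of $\varpi^{n-m}L^*$ in $L^*$. By \eqref{bch}, it defines a character of $K_m/K_n$:
\[
\chi_\Omega(\exp Y)=\psi(\varpi^{-n}B(\xi,Y))\qquad(\xi\in\Omega).
\]
A superscript $\Omega$ will denote the $\chi_\Omega$-eigenspace. Set $k_\Omega(x)=\sum_\phi|\phi(x)|^2$, where $\phi$ runs over an orthonormal basis of $L^2(X)^\Omega$. Define $k^{\disc}_\Omega$ and $k^{\cusp}_\Omega$ in the same way. The next lemma is the Fourier inversion identity behind the $\theta$-split side, transported to the group.

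\begin{lemma}\label{kernel}
We have $k_\Omega(Hg)=q^{nd}\vol\{\xi\in\fq:g^{-1}\xi g\in\Omega\}$.
\end{lemma}

\begin{proof}
Let $x=Hg$. The left side is $\vol(xK_m)^{-1}$ if $\chi_\Omega$ is trivial on the stabilizer of $x$ in $K_m$, and zero otherwise. By Lemma \ref{orbit} and duality, the first case occurs exactly when $\Omega$ meets $g^{-1}\fq g$. The set on the right is then a coset of $\varpi^{n-m}\Lambda_g$. By Lemma \ref{orbit}, both sides equal $q^{md}\vol(\Lambda_g)$.
\end{proof}

Define $k_\Omega^{\el}$ by the same formula, with $\fq_{\el}$ in place of $\fq$. Fix a small $\epsilon$ with $0<\epsilon\le1/100$, and put $j=\lfloor\epsilon n\rfloor$. Call a cell \emph{good} if $|\Delta|\geq q^{-j}$ everywhere on it, and \emph{bad} otherwise. The polynomial $\Delta$ varies by $O(q^{m-n})$ on a cell, so $|\Delta|<q^{-j}$ everywhere on a bad cell.

\begin{prop}\label{good}
If $\epsilon$ is small enough and $n$ is large, then every good cell satisfies
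\[
k_\Omega^{\cusp}=k_\Omega^{\disc}=k_\Omega^{\el}.
\]
\end{prop}

\begin{proof}
Let $C$ be the constant of Lemma \ref{linear}. Choose $\epsilon$ so that, for large $n$, we have $Cj\le n-m$ and $gL_mg^{-1}\supset L[0.54]$ for all $g\in G_{Cj}$.

Suppose first that $\Omega$ meets $E_j'$. Then it misses $E_j$ by Lemma \ref{linear}(b), so $k_\Omega^{\el}=0$. Write a point of $\Omega\cap E'_j$ as $g^{-1}Zg$, as in Lemma \ref{linear}(a). If a discrete series contained a $\chi_\Omega$-eigenvector $v\ne0$, then $gv$ would contradict Lemma \ref{split}. So all three functions vanish.

Now suppose that $\Omega$ misses $E'_j$. Then $k_\Omega=k_\Omega^{\el}$ by Lemma \ref{kernel}, and this function is supported in $X_{Cj}$ by Lemma \ref{linear}(c). So $L^2(X)^\Omega$ is a finite-dimensional space of compactly supported functions.

Let $\mathcal V$ be the closed subrepresentation that it generates. The commutant of $G$ on $\mathcal V$ acts faithfully on $L^2(X)^\Omega$, so it is finite-dimensional. Hence $\mathcal V$ is a finite sum of discrete series. Each summand contains a nonzero element of $L^2(X)^\Omega$. Its smooth vectors are finite combinations of translates of that element, so it is cuspidal. Thus $k_\Omega^{\cusp}=k_\Omega^{\disc}=k_\Omega$.
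\end{proof}

\subsection{The Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $\varphi(\xi)$ by $\varphi(\varpi^{-a}\xi)$ and $n$ by $n+a$ changes neither $f_n$ nor the main term. So we may assume that $\varphi$ is supported in $L^*$, for our one fixed lattice $L$. Absolute convergence of $J_{\el}(\varphi,u)$ then follows from Lemma \ref{volume}.

For large $n$, the function $\varphi$ is constant on each cell, and $R(f_n)$ is the sum of $\varphi(\Omega)$ times the projection onto $L^2(X)^\Omega$. The operator $R(f_n)P_\bullet$ has finite rank by Theorem \ref{ball}. Therefore
\[
\tr\bigl(u\,R(f_n)P_\bullet\bigr)-q^{nd}J_{\el}(\varphi,u)
=\sum_\Omega\varphi(\Omega)\int_Xu\cdot\bigl(k^\bullet_\Omega-k^{\el}_\Omega\bigr).
\]
The good cells contribute nothing, by Proposition \ref{good}.

The space $L^2_\bullet(X)^\Omega$ consists of $K_n$-fixed vectors. By Theorem \ref{ball}, it embeds in $L^2(X_{Cn})^\Omega$. Hence Lemma \ref{kernel} and \eqref{vol1} give
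\[
\sum_{\Omega\text{ bad}}\int_Xk_\Omega^\bullet
=\sum_{\Omega\text{ bad}}\dim L^2_\bullet(X)^\Omega
\le\sum_{\Omega\text{ bad}}\int_{X_{Cn}}k_\Omega
=O\bigl(n^rq^{nd-\delta_0j}\bigr).
\]
By \eqref{vol2}, the same bound holds for $\sum_{\Omega\text{ bad}}\int_Xk_\Omega^{\el}$. The theorem follows, with any positive $\delta<\epsilon\delta_0$.
\end{proof}

We end with a check on the normalization of the constant.

\begin{example}
Let $p$ be odd, $G=PGL_2(F)$, and $H$ the diagonal torus. Take $L=\mathfrak{sl}_2(\cO)$ and let $B$ be the trace form. The $PGL_2(\cO)$-orbits on $X$ are indexed by the distance $k\geq0$ from a vertex of the tree to the apartment of $H$. The integral of $\vol(\Lambda_g)$ over the $k$-th orbit is $1+q^{-1}$ for $k=0$, and $1-q^{-2}$ for $k\geq1$.

On $\Lambda_g$ the form $-\det$ is equivalent to $a^2-\varpi^{2k}b^2$, and an element is elliptic when this value is not a square. That happens with probability $q^{-k}p_0$, where $p_0=1-(q^2+1)/(2(q+1)^2)$. So
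\[
c(L)=p_0\Bigl(1+\frac1q+\frac{1-q^{-2}}{q-1}\Bigr)=\frac{q^2+4q+1}{2q^2}.
\]
Every supercuspidal representation of $PGL_2(F)$ occurs exactly once in $L^2(X)$. Summing the classical formulas for $\dim\pi^{K_n}$ over them gives the leading term $\frac12(q^2+4q+1)\,q^{2n-2}$, in agreement with Corollary \ref{weyl}.
\end{example}

\end{document}
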